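# Local Lagrangian knots exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large even $n$, and for infinitely many odd $n$, we construct a Lagrangian embedding $\mathbb R^n\to\mathbb R^{2n}$ that is standard outside a compact set and cannot be unknotted by a compactly supported Hamiltonian isotopy. We deduce that the nearby Lagrangian conjecture fails for the spheres of these dimensions and for all tori of dimension at least $1735$.

## 1. Introduction

The local Lagrangian knot problem goes back to Arnold [Ar]. It asks whether a Lagrangian plane in $\mathbb R^{2n}$ that is flat outside a compact set must be Hamiltonian isotopic to the flat plane. The nearby Lagrangian conjecture asks whether every closed exact Lagrangian in $T^*M$ is Hamiltonian isotopic to the zero section.

**Known results.** Local knots are trivial for $n=2$ (Eliashberg–Polterovich [EP]). The nearby Lagrangian conjecture holds for $S^2$ [Hi], for $T^2$ [DGI], and for the Klein bottle [GWY]. In all dimensions, nearby Lagrangians are simple homotopy equivalent to the base [AK], and local knots have trivial stable Gauss map [Kr]. Kragh [Kr] and Álvarez-Gavela–Igusa–Sullivan [AIS] defined possible obstructions coming from Waldhausen's $K$-theory.

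In September 2026, OpenAI [OAI] disproved the conjecture for $M=S^9\times S^{N-1}$, with $N$ large. That obstruction is pulled back from the factor $S^9$, and the second factor is used to remove double points. To my knowledge, the local problem and the cases of spheres and tori have remained open in every dimension $n\ge3$.

**Theorem.** *Let $n$ be a sufficiently large even integer, or let $n=2p^2+2p-5$ for a prime $p\ge 29$.*

1. *There is a Lagrangian embedding $\mathbb R^n\to T^*\mathbb R^n$, equal to the zero section outside a compact set, whose image is not carried to the zero section by any compactly supported Hamiltonian isotopy.*
2. *Let $M=M_0\times X$ be closed and connected, where $M_0$ is stably parallelizable of dimension $n$. Then $T^*M$ contains a closed exact embedded Lagrangian, diffeomorphic to $M$, that is not Hamiltonian isotopic to the zero section.*
3. *Let $M'$ be closed, connected and stably parallelizable of dimension $n-1$. Then the space of closed exact Lagrangians in $T^*M'$ has a noncontractible loop based at the zero section.*

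Part 2 applies to $S^n$ and, taking $p=29$, to $T^d$ for all $d\ge1735$. Parts 2 and 3 show that the space of nearby Lagrangians in $T^*S^d$ is noncontractible for every large $d$. Part 1 remains open in the other dimensions.

**Method.** Our use of stabilization echoes that of Nadler and Tanaka [NT]. They stabilize by extra cotangent directions and read a higher Lagrangian cobordism as a single Lagrangian. Cobordisms then form a spectrum, on which the stable stems $\pi_*^s$ act. A local knot is a higher cobordism of the point. We start from a $k$-dimensional such cobordism that is only immersed, given by a family of generating functions. We multiply it geometrically by a class $\theta\in\pi_m^s$, and use the $m$ stabilizing directions to remove its double points. No theorem of [NT] is needed.

Sections 3 and 4 adapt the obstruction and the embedding mechanism of [OAI], with proofs. The new point is that this mechanism can be run along a framed manifold representing a nonzero stable stem (Section 5), and that the resulting top-dimensional obstruction can be nonzero (Section 6).

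## 2. Tubes and $h$-cobordisms

For a compact manifold $X$, let $C(X)$ be the concordance group. Let $H(X)=BC(X)$ be the trivial component of the space of $h$-cobordisms on $X$. Let $\mathrm{Wh}$ be the cofibre of the unit $\mathbb S\to K(\mathbb S)$, and put $\mathcal H=\Omega^{\infty+1}\mathrm{Wh}$.

Igusa [Ig] proved that $C(X)\to C(X\times I)$ is $j$-connected if $\dim X\ge\max(2j+7,3j+4)$. Together with the stable parametrized $h$-cobordism theorem [WJR], and the fact that the Whitehead functor preserves connectivity of maps, this gives:

> **(H)** Let $k\ge3$. If $X$ is $(k+2)$-connected and $\dim X\ge3k+4$, the natural map $H(X)\to\mathcal H$ is an isomorphism on $\pi_i$ for $i\le k$. Between such manifolds, the same holds for stabilization $W\mapsto W\times I$ and for extension along codimension zero embeddings.

Let $N=a+b$ and $Q_0(u,v)=-|u|^2+|v|^2$ on $\mathbb R^a\times\mathbb R^b$. Consider $C^1$ functions $g$ on $\mathbb R^N$ that are positively homogeneous of degree two and have no critical point except $0$. Give them the $C^1$ topology on $S^{N-1}$. We use three spaces of such functions:

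- $\mathcal T_{a,b}$ is the component of $Q_0$.
- $\mathcal Q_{a,b}\subset\mathcal T_{a,b}$ consists of the quadratic forms of signature $(a,b)$.
- $\mathcal P_{a,b}\subset \mathcal T_{a,b}$ is the component of $Q_0$ among functions negative on $S^{a-1}\times0$ and positive on $0\times S^{b-1}$.

Compact families can be smoothed on the sphere, and the defining functions of a domain form a convex set. So, up to weak equivalence, we may replace $g$ by its *tube*
$$A(g)=\{g\le0\}\cap S^{N-1}.$$

Adding positive and negative squares gives colimits $\mathcal T$, $\mathcal Q\simeq BO$ and $\mathcal P$. Direct sum is associative, commutative and natural in linear isometries. By Boardman–Vogt [BV], $\mathcal Q\to\mathcal T$ is therefore a map of connected infinite loop spaces.

This is Waldhausen's rigid tube map [Wa]; see [AIS, §3.6] and [OAI, §2] for this model. Bökstedt [Bö] proved that it is a rational equivalence. Since $\pi_nBO$ is $0$, $\mathbb Z/2$ or $\mathbb Z$, we obtain:

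> **(B)** The image of $\pi_n\mathcal Q\to\pi_n\mathcal T$ has no odd torsion.

The next two lemmas are a form of Waldhausen's tube fibration [Wa]. We include proofs because we need an explicit range.

**Lemma 2.1.** *Let $k\ge3$, $a,b\ge k+4$ and $a+b\ge3k+6$. Then there are maps $\mathcal P\leftarrow\mathcal P_{a,b}\to\mathcal H$, the first being the inclusion, that are isomorphisms on $\pi_i$ for $i\le k$.*

*Proof.* Let $A_-$ be a thin round tube about $S^{a-1}$, with boundary $Z=S^{a-1}\times S^{b-1}$. The space of outer collars of $A_-$ that avoid $S^{b-1}$ is contractible. Its quotient by the free action of $C(Z)$ is the standard component of the space of tubes that contain $A_-$ in their interior and avoid $S^{b-1}$. Letting $A_-$ shrink gives
$$\mathcal P_{a,b}\simeq H(Z),\qquad A\mapsto A\setminus\operatorname{int}A_-.$$
Now (H) gives the map to $\mathcal H$.

The tube $A(g+t^2)$ is $A(g)\times I$ with rounded corners. Thus $\mathcal P_{a,b}\to\mathcal P_{a,b+1}$ corresponds to
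$$H(Z)\to H(Z\times I)\to H(\partial(A_-\times I)).$$
By (H), this is an isomorphism on $\pi_i$ for $i\le k$. The symmetry $g\mapsto-g$ gives the same conclusion for adding a negative square. ∎

**Lemma 2.2.** *If $\operatorname{coker}(J:\pi_nO\to\pi_n^s)$ has no $p$-torsion, then $\pi_n\mathcal P\to\pi_n\mathcal T$ kills no element of order $p$.*

*Proof.* It suffices to work at a finite stage with $b\gg a\gg n$. Let $\mathcal E$ be the standard component of the space of pairs $(A,e)$, where $A$ is a tube and $e:S^{a-1}\hookrightarrow\operatorname{int}A$ is an embedding.

Forgetting $A$ is a fibration over $\operatorname{Emb}(S^{a-1},S^{N-1})$, which is highly connected by general position. The collar argument above, without the condition of avoiding $S^{b-1}$, shows that $\mathcal P_{a,b}$ includes as an equivalence into a component of the fibre. Hence $\pi_n\mathcal P_{a,b}\cong\pi_n\mathcal E$.

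Forgetting $e$ is a fibration over the space of tubes. By general position, its fibre has
$$\pi_n\operatorname{Emb}(S^{a-1},\operatorname{int}A(Q_0))\cong\pi_n(\operatorname{Map}(S^{a-1},S^{a-1}),\mathrm{id})\cong\pi_n^s .$$
The image of $J$ dies in $\pi_n\mathcal E$, because $O(a)\to\mathcal E$ factors through the highly connected Stiefel manifold $V_a(\mathbb R^N)$. So the kernel of $\pi_n\mathcal P_{a,b}\to\pi_n\mathcal T_{a,b}$ is a quotient of $\operatorname{coker}J$. ∎

## 3. The obstruction

A smooth function $f:M\times\mathbb R^N\to\mathbb R$ *generates* an embedded Lagrangian $L\subset T^*M$ if $\nabla_wf$ is transverse to $0$ and $(y,w)\mapsto(y,\partial_yf)$ maps its zero set diffeomorphically to $L$. Such an $L$ is exact.

Call $f$ *admissible, with asymptote* $g:M\to\mathcal T_{a,b}$, if $g$ is continuous and
$$|\nabla_w(f_y-g_y)|\le C,\qquad |\partial_yf|\le C(1+|w|^2).$$

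**Proposition 3.1.** *Let $M$ be closed, and let $L$ be generated by an admissible $f$ with asymptote $g$. If $L$ is Hamiltonian isotopic to the zero section, then $g:M\to\mathcal T$ is homotopic to a map into $\mathcal Q$.*

Step 1 below is a version of Sikorav's theorem [Si]. Step 2 follows ideas of [Kr] and [OAI].

*Proof.* **Step 1: transporting $f$.** By Banyaga's fragmentation lemma [Ba], a compactly supported Hamiltonian diffeomorphism is a product of $C^1$-small ones, each compactly supported over a chart $\mathbb R^d\subset M$. For such a factor $\psi$, there is a compactly supported function $h(Y,\eta)$ such that $\psi(y,\eta)=(Y,\eta')$ exactly when
$$y=Y+\partial_\eta h,\qquad \eta'=\eta+\partial_Yh .$$

Choose $r\geq 1$ and $c>0$ with $|\nabla_wf|\ge c|w|$ for $|w|\ge r$. Choose three compactly supported cutoffs:

- $\rho(Y)$ equals $1$ near the projection $K$ of $\operatorname{supp}h$.
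- $\kappa(u)\in\mathbb R^d$ equals $u$ near $0$ and near all values of $\partial_\eta h$.
- $\chi(w)\in[0,1]$ equals $1$ near $\{|w|\le r\}$ and satisfies $|\nabla\chi|\le\epsilon/|w|$.

Put
$$f'(Y;w,u,\eta)=f\big(Y+\rho(Y)\chi(w)\kappa(u),w\big)-\langle\eta,u\rangle+h(Y,\eta).$$
This differs from $f-\langle\eta,u\rangle+h$ by a function compactly supported in $(Y,w,u)$. So it extends over $M$ and is admissible, with asymptote $g\oplus(-\langle\eta,u\rangle)$.

For $|w|\ge r$ we have $|\nabla_wf'|\ge(c-C'\epsilon)|w|>0$ when $\epsilon$ is small. Also, $\partial_\eta f'=0$ means $u=\partial_\eta h$. Hence $\chi=1$ and $\kappa(u)=u$ near all fibre critical points.

Where $\rho\equiv1$, put $y=Y+u$. The critical equations are
$$\nabla_wf(y,w)=0,\qquad \eta=\partial_yf(y,w),\qquad y=Y+\partial_\eta h.$$
They are successively regular in $(y,w)$, $\eta$ and $Y$. The generated covector is $\eta+\partial_Yh$, so $f'$ generates $\psi(L)$ there. Away from $K$, the equations give $u=0$ and $\nabla_wf=0$, and they determine $\eta$. There $f'$ generates $L$, which agrees with $\psi(L)$.

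Iterating, we may assume that $L$ is the zero section, without changing the stable class of $g$. Each $f_y$ then has exactly one critical point, and it is nondegenerate.

**Step 2: families with one critical point.** Add squares so that $b\gg a\gg\dim M$. Choose a family $\tilde g$, smooth away from $w=0$, with $|\nabla(g-\tilde g)|\le\delta|w|$. Interpolate from $f$ to $\tilde g$ on $R\le|w|\le2R$. The new gradient differs from $\nabla g$ by $O(1)+O(\delta|w|)$, so no critical points appear when $\delta$ is small and $R$ is large. After rescaling, we may assume that $f=g$ near the boundary of the unit ball $B$, and that the critical point lies inside.

All the following constructions are fibrewise over $M$. Let $E^\pm$ be the positive and negative eigenbundles of the Hessian. Choose Morse charts modelled on $E^-\oplus E^+$, a small Morse ball $U$, and a metric that is Euclidean in the charts and near $\partial B$.

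Along the gradient flow near $\partial B$,
$$(|w|^2)'=4g,\qquad (|w|^2)''=4|\nabla g|^2>0.$$
Thus trajectories enter $B$ through the interior of $A=A(g)$, leave through its complement, and touch $B$ from outside along $\partial A$.

The trajectories in $B$ that meet $U$ form a handle $V\cong D(E^-)\times D(E^+)$. It meets $A$ in $T\cong S(E^-)\times D(E^+)$. Let $W=A\setminus\operatorname{int}T$.

Up to homotopy, $B$ is $A\simeq S^{a-1}$ with one cell attached along the core of $T$. So $E^-$ has rank $a$ and $T\subset A$ is a homotopy equivalence. The manifold $W$ and its boundary components are simply connected. By excision and duality, $W$ is an $h$-cobordism on $\partial T$, and each individual fibre is a product.

The trajectories starting in $W$ fill the rest of $B$. They form $W\times I$, with $\partial A\times I$ rounded off. Therefore
$$B\cong V\cup_{\partial T\times I}(W\times I).$$
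The handle $V$ is $U$ with a collar added. So the fibrewise map
$$H(\partial T)\to H(\partial T\times I)\to H(\partial V)$$
sends the section $W$ to the section $B\setminus\operatorname{int}U$. The latter is trivial, since shrinking, translating and linearizing isotopes the discs $U$ to a round disc. By (H), the fibrewise map is an isomorphism on $\pi_i$ for $i\le\dim M+1$. Obstruction theory now shows that $W\cong\partial T\times I$ as a bundle of $h$-cobordisms.

Hence the family $A$ is isotopic to $T$, a tubular neighbourhood of a fibrewise embedding $S(E^-)\to S^{N-1}$. Since $b\gg a$, this embedding is fibrewise isotopic to the linear one. So $g$ is homotopic to a family of quadratic forms. ∎

## 4. Multiplying by a framed manifold

Define $\gamma:\mathcal T_{a,b}\to\operatorname{Map}(S^{N-1},S^{N-1})$ by $\gamma(g)=\nabla g/|\nabla g|$.

**Proposition 4.1.** *Let $\alpha\in\pi_k\mathcal T_{a,b}$ with $k\ge2$. Let $F$ be a closed manifold with a submersion $x:F\to S^{N-1}$. Let $F\times\mathbb R^k\subset\mathbb R^n$ be an open embedding, with Pontryagin–Thom map $\theta_F:S^n\to S^k$.*

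*Then there is an admissible $f$ on $\mathbb R^n\times\mathbb R^N$, equal to $Q_0$ over the complement of a compact set, that generates an embedded Lagrangian $L$ and whose asymptote represents $\alpha\circ\theta_F$. If $\gamma_*\alpha=0$, then $L$ is the image of an embedding of $\mathbb R^n$ that is standard outside a compact set.*

*Proof.* Represent $\alpha$ by a smooth family $g_z$, $z\in\mathbb R^k$, with $g_z=Q_0$ for $|z|\ge1$. Put
$$G_z=Q_0+\chi(|w|)(g_z-Q_0),$$
where $\chi$ vanishes near $0$ and equals $1$ on $[1,\infty)$. Let $\rho(z)$ be compactly supported and equal to $1$ for $|z|\le2$. For $(\xi,z)\in F\times\mathbb R^k$, set
$$f(\xi,z;w)=G_z(w)-R(z)\langle x(\xi),w\rangle,\qquad R(z)=\rho(z)e^{\lambda(z_1+3)} .$$
Extend by $Q_0$ over the rest of $\mathbb R^n$. This function is admissible and has the required asymptote.

Choose $c>0$ with $|\nabla g_z(v)|\ge c|v|$ for all $z$ and $v$. Then choose $\lambda$ so that
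$$e^\lambda>\max_{z,\ |w|\le1}|\nabla G_z(w)|,\qquad \lambda>C:=\max_{z,\ |v|\le1/c}|\partial_{z_1}\nabla g_z(v)| .$$

For $|z|>1$, each fibre function is a nondegenerate quadratic polynomial, so $f$ generates a graph there.

For $|z|<2$, all fibre critical points have $|w|>1$. Writing $w=Rv$, the critical equation becomes
$$\nabla g_z(v)=x(\xi),\tag{1}$$
which forces $|v|\le1/c$.

*Transversality.* The $\xi$-derivatives of $\nabla_wf$ span $x^\perp$, because $x$ is a submersion. The $z_1$-derivative is $R(\partial_{z_1}\nabla g_z(v)-\lambda x)$. Its $x$-component is nonzero because $\lambda>C$.

*Injectivity.* The generated covector has components
$$\partial_\xi f=-R^2\langle dx,v\rangle,\qquad \partial_{z_1}f=R^2\big(\partial_{z_1}g_z(v)-\lambda\langle x,v\rangle\big).$$
Suppose two solutions $v,v'$ of (1) give the same covector. The first formula gives $v-v'=sx$ for some real $s$. The second gives
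$$\lambda|s|=|\partial_{z_1}g_z(v)-\partial_{z_1}g_z(v')|\le C|s|,$$
so $s=0$. The generated immersion is thus injective and proper, hence an embedding.

Finally, put $\omega=v/|v|$. By (1) and homogeneity, the part of $L$ over $\{|z|<2\}$ is the pullback of the fibre bundle $F\to S^{N-1}$ along $(z,\omega)\mapsto\gamma(g_z)(\omega)$. If $\gamma_*\alpha=0$, this map is homotopic, relative to $\{|z|\ge3/2\}$, to $(z,\omega)\mapsto\gamma(Q_0)(\omega)$. Since $\gamma(Q_0)$ is a diffeomorphism, homotopy invariance of pullbacks gives the required parametrization of $L$. ∎

**Remark 4.2.** The transversality and injectivity arguments used only the variables $\xi$ and $z_1$. So the restriction of $f$ to each slice $z_k=\text{const}$ also generates an embedded Lagrangian.

## 5. Framed manifolds that fibre over spheres

**Proposition 5.1.** *Let $N\ge3$ and $l\ge3$, and let $m\ge4N$ be even. Suppose $\theta\in\pi_m^s$ has odd order and desuspends to $\pi_{m+l-1}(S^{l-1})$. Then there are a closed manifold $F^m$, a submersion $F\to S^{N-1}$, and an embedding $F\times\mathbb R^l\subset\mathbb R^{m+l}$ whose stable Pontryagin–Thom class is $\pm\theta+\tau$, with $2\tau=0$.*

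*Proof.* For even $m$, the Kervaire–Milnor map $\Theta_m\to\operatorname{coker}J$ is injective, and its image has index at most two [KM]. Choose a homotopy sphere $\Sigma$ of odd order that maps to $[\theta]$. The image of $J$ has order at most two in this degree, so every stable framing of $\Sigma$ represents $\theta$ up to an element of order at most two. Put
$$F=(S^{N-1}\times S^{m-N+1})\,\#\,\Sigma .$$

*The embedding* (compare Levine [Le]). The desuspension of $\theta$ gives a map from $S^m$ to the degree one self-maps of $S^{l-1}$. Coning gives a fibre homotopy self-equivalence of the pair $S^m\times(D^l,S^{l-1})$. Its normal invariant is, up to sign, the image of $\theta$ in $\pi_m(G/O)$. The same is true of $\Sigma\times D^l\to S^m\times D^l$.

Both $S^m\times D^l$ and its boundary are simply connected. By the $\pi$–$\pi$ theorem [Wl], homotopy equivalences of pairs with this target and equal normal invariants have diffeomorphic sources. Therefore
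$$\Sigma\times D^l\cong S^m\times D^l\subset\mathbb R^{m+l}.$$
Take the framed connected sum with the standard, framed nullbordant copy of $S^{N-1}\times S^{m-N+1}$. This embeds $F$ as required.

*The fibration.* We show that $\Sigma$ lies deep in the Gromoll filtration. Results of this kind away from $2$ are due to Burghelea–Lashof [BL]. Write $\mathcal D_d=\operatorname{Diff}_\partial(D^d)$. The fibrations $\mathcal D_{d+1}\to C(D^d)\to\mathcal D_d$ have connecting maps
$$\pi_{N-2}\mathcal D_{m-N+1}\to\cdots\to\pi_1\mathcal D_{m-2}\to\pi_0\mathcal D_{m-1}=\Theta_m .\tag{2}$$
Let $r$ be conjugation by reflection in the first coordinate. It acts compatibly on these fibrations, and it acts by $-1$ on $\Theta_m$.

Let $1\le i\le N-2$ and $d=m-i-1$. Then $d-1\ge3i+6$, so Igusa's theorem makes stabilization
$$\pi_{i-1}C(D^{d-1})\to\pi_{i-1}C(I\times D^{d-1})$$
surjective. Stabilization rotates a concordance through a half-plane, and the result is symmetric under reflection of the new coordinate. Hence $r$ acts trivially on $\pi_{i-1}C(D^d)$.

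It follows that for any $y\in\pi_{i-1}\mathcal D_{d+1}$, the class $y-ry$ lifts to $\pi_i\mathcal D_d$. Its image in $\Theta_m$ is twice that of $y$. By induction, the image of (2) contains $2^{N-2}\Theta_m$, and so contains $\Sigma$.

Use a preimage of $\Sigma$ as the clutching function of an $S^{m-N+1}$-bundle over $S^{N-1}$. The total space is obtained from the product by cutting along $S^{N-2}\times S^{m-N+1}$ and regluing. The gluing map is supported in an $(m-1)$-disc, where it represents $\Sigma$. With suitable orientations, the total space is therefore $F$. ∎

## 6. Nonzero products

The groups $\pi_*\mathcal H=\pi_{*+1}\mathrm{Wh}$ form a module over $\pi_*^s$.

**Proposition 6.1.** *For each $n$ in the Theorem, there are an odd prime $p$, a decomposition $n=k+m$ with $k\ge5$, $m$ even and $m\ge12k+24$, and classes $\alpha\in\pi_k\mathcal H$ and $\theta\in\pi_m^s$, such that:*

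- *(a) $p\theta=0$, and $\theta$ desuspends to $\pi_{m+k-2}(S^{k-2})$;*
- *(b) $\alpha\theta\ne0$;*
- *(c) neither $\pi_k^s$ nor the cokernel of $J$ in degree $n$ has $p$-torsion.*

Put $q=2p-2$ and $\mu=p^2-p-1$. For even $n$ we first choose the prime.

**Lemma 6.2.** *For every sufficiently large integer $\nu$ there is a prime $p$ such that*
$$\nu=t\mu+p(s-1)+i,\qquad 30\le t\le p-1,\quad 1\le s\le t-2,\quad s<i\le p-3 .$$

*Proof.* We use the equidistribution estimate of [MRSTT, §1]. Write $e(x)=e^{2\pi\sqrt{-1}x}$. If $I\subset[P,2P]$ is an interval, and $A,B$ are real numbers bounded by a fixed power of $P$, then
$$\sum_{p\in I}e\Big(\frac Ap+\frac B{p^2}\Big)=\int_Ie\Big(\frac Ax+\frac B{x^2}\Big)\frac{dx}{\log x}+O\Big(\frac P{\log^2P}\Big).$$

Take $P=2\nu^{1/3}$, $I=[P,1.01P]$ and $(A,B)=\nu(h_1,h_2)$, for a fixed nonzero pair of integers $(h_1,h_2)$. For large $\nu$, the derivative of the phase is monotone and bounded away from zero, so the integral is $O(1)$. By Weyl's criterion, the points $(\nu/p,\nu/p^2)$, for $p\in I$, equidistribute modulo $1$ as $\nu\to\infty$. So we can choose $p\in I$ with fractional parts
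$$\{\nu/p\}\in[0.25,0.5],\qquad\{\nu/p^2\}\in[0.9,0.95].$$

Define $t,s,i$ by division with remainder, first by $\mu$ and then by $p$. We have $\nu/p^3\in[0.121,0.125]$ and
$$\nu/\mu=\nu/p^2+\nu/p^3+O(1/p).$$
For large $\nu$, this gives $0.12\le t/p\le0.13$ and $s/p\le0.08$. Finally, $i\equiv\nu+t\pmod p$, so $0.37\le i/p\le0.63$. ∎

*Proof of Proposition 6.1.* We work $p$-locally, and write ANSS for the Adams–Novikov spectral sequence. We use three standard facts.

First, in stems below $p^2q-2$, the ANSS $E_2$-term of the sphere in filtration at least two has $\mathbb F_p$-basis
$$\beta_1^r\beta_s,\quad\alpha_1\beta_1^r\beta_s\qquad(r\ge0,\ 1\le s\le p-1).\tag{3}$$
Filtration one is the image of $J$, and lies in stems congruent to $-1$ modulo $q$ [Ra, §4.4]. The class $\alpha_1$ has filtration one and internal degree $q$. The class $\beta_s$ has filtration two and internal degree $(sp+s-1)q$, so its stem is $2s\mu+2p(s-1)$.

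Second, $\beta_s$ is realized by an element of order $p$: include the bottom cell of the $2p$-dimensional complex $V(1)$, apply its self-map of degree $2p^2-2$ a total of $s$ times, and project to the top cell [Sm].

Third, $\Sigma^\infty\mathbb{CP}^\infty\simeq\bigvee_{i=1}^{p-1}X_i$, where $X_i$ has one cell $e_j$ in each dimension $2i+jq$, $j\ge0$ [MNT].

**The classes.** In each case we choose $\theta$ and a class $y\in\pi_kX_i$.

*Even case.* Apply Lemma 6.2 to $\nu=n/2$. Let $\iota$ be the bottom cell of $X_i$, and put
$$y=\iota\beta_1^2,\qquad\theta=\beta_1^{t-s-2}\beta_s .$$
Then $k=4\mu+2i$ and $m\ge56\mu\ge12k+24$. By Freudenthal's theorem, the self-map of $V(1)$ is realized by a map of spaces with target $\Sigma^{2p^2+2p}V(1)$. So each $\beta_s$, and hence $\theta$, desuspends to $S^{2p^2+4p}$. Since $2p^2+4p\le k-2$, this proves (a).

*Odd case.* Take $i=1$. The two-cell skeleton of $X_1$ is the cone on $\alpha_1$. Since $\alpha_1^2=0$, it carries a class $y$ of degree $k=4p-3$ that projects to $\alpha_1$ on $e_1$. Put $\theta=\beta_1$. Then $m=2\mu$ and $k+m=2p^2+2p-5$. The inequality $m\ge12k+24$ holds for $p\ge29$.

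Serre's theorem [Se] says that $\pi_h(S^{2j-1})\to\pi_{h+2}(S^{2j+1})$ is $p$-locally onto for $h\le2pj-3$. So $\beta_1$ desuspends to $S^{2p-1}$, which proves (a).

**Proof of (c).** In both cases $n<2p\mu$, so (3) applies.

For an even-stem class in (3), half the stem has remainder divisible by $p$ on division by $\mu$. In the even case, the remainders of $k/2$ and $n/2$ are $i$ and $p(s-1)+i$. Neither is divisible by $p$.

In the odd case, $k=2q+1$ lies below the stem of $\beta_1$ and is not congruent to $-1$ modulo $q$. The only classes of (3) in stems at most $n=2\mu+2q+1$ have stems $2\mu$ and $2\mu+q-1$. This proves (c).

**The product $y\theta$ is nonzero.** Filter the ANSS $E_2$-term of $X_i$ by cells. In $H^*(\mathbb{CP}^\infty;\mathbb F_p)=\mathbb F_p[x]$ we have
$$P^1x^{i+j(p-1)}=(i-j)\,x^{i+(j+1)(p-1)}.$$
So the first differential of the resulting algebraic Atiyah–Hirzebruch spectral sequence is, up to a unit,
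$$d_1(z\,e_{j+1})=(i-j)\,\alpha_1z\,e_j .\tag{4}$$

In the even case, put $r=t-s\ge2$. The product is represented by $\beta_1^r\beta_s\,e_0$. A differential hitting it must start in filtration $2r+1$ and the same internal degree. By (3), the only candidates are
$$\alpha_1\beta_1^{r-1}\beta_{s'}\,e_j,\qquad j=p-1+(s-s')(p+1),\quad 1\le s'\le s .$$
Here $j\equiv s-s'-1\not\equiv i\pmod p$, because $s<i\le p-3$. By (4), every candidate is a $d_1$-boundary. So the product is not hit.

In the odd case, the product is represented by $\alpha_1\beta_1e_1$. The only candidate to hit it is $\beta_1e_2$, by a $d_1$. The coefficient in (4) is $1-1=0$.

So in both cases the product is nonzero in the ANSS $E_2$-term of $X_i$, in filtration at most $2p-2$. All internal degrees in this spectral sequence are congruent to $2i$ modulo $q$. Every nonzero differential therefore raises filtration by at least $2p-1$, and none can hit the product. Hence $y\theta\ne0$ in $\pi_nX_i$.

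**Lifting to $\mathrm{Wh}$.** Let $\mathbb{CP}^\infty_{-1}$ be the stunted projective spectrum with cells in dimensions $-2,0,2,\dots$. The obstruction to lifting a class of degree $h$ from $\Sigma^\infty\mathbb{CP}^\infty$ to $\mathbb{CP}^\infty_{-1}$ lies in $\pi^s_{h+1}\oplus\pi^s_{h-1}$. This group vanishes $p$-locally for $h=2i\le2p-6$ and for $h=4p-3$. So $y$ lifts to a torsion class $\tilde y$. In the even case we lift $\iota$ and multiply by $\beta_1^2$. In the odd case any lift is torsion, since its degree is odd.

Now complete at $p$. We use theorems of Dundas, Bökstedt–Hsiang–Madsen and Bökstedt–Madsen, as stated in [BM, §§1–2]:
$$K(\mathbb S)\simeq K(\mathbb Z)\times_{TC(\mathbb Z)}TC(\mathbb S),$$
$$TC(\mathbb S)\simeq\mathbb S\vee\Sigma\mathbb{CP}^\infty_{-1},\qquad TC(\mathbb Z)_{\ge0}\simeq j\vee\Sigma j\vee\Sigma^3ku .$$
Here the summand $\mathbb S$ is the unit, and $j$ is the image of $J$ spectrum. In positive degrees, $\pi_*TC(\mathbb Z)$ thus has torsion only in degrees congruent to $0$ or $-1$ modulo $q$.

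In our two cases, $k+1\equiv2i-3$ or $k+1\equiv2\pmod q$, and neither is $0$ or $-1$. So the torsion class $\tilde y\in\pi_{k+1}TC(\mathbb S)$ maps to zero in $TC(\mathbb Z)$, and lifts to $\pi_{k+1}K(\mathbb S)^\wedge_p$.

The group $\pi_{k+1}K(\mathbb S)$ is finitely generated, so some integral class agrees with this lift modulo $p$. Let $\alpha$ be its image in $\pi_{k+1}\mathrm{Wh}$. Since $p\theta=0$, the spectrum map
$$\mathrm{Wh}\to(\Sigma\mathbb{CP}^\infty_{-1})^\wedge_p\to(\Sigma X_i)^\wedge_p$$
sends $\alpha\theta$ to $y\theta\ne0$. This proves (b). ∎

This way of finding torsion in $\mathrm{Wh}$ is due to Rognes [Ro] and Blumberg–Mandell [BM]. The odd case lies within the range computed in [Ro].

## 7. Proof of the Theorem

Take $p,k,m,\alpha,\theta$ from Proposition 6.1. Lemma 2.1, applied at a very large stage, identifies $\pi_i\mathcal P$ with $\pi_i\mathcal H$ for $i\le n$. The identification is induced by maps of spaces, so it respects precomposition with maps of spheres.

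Now put $a=k+4$, $b=2k+2$ and $N=3k+6$. By Lemma 2.1 again, $\alpha$ comes from $\pi_k\mathcal P_{a,b}$. Multiply it by $2|\pi_k^s|$, which is prime to $p$. The product $\alpha\theta$ remains nonzero, and now $\gamma_*\alpha\in\pi_k^s$ vanishes.

Since $m\ge4N$, Proposition 5.1 with $l=k-1$ gives a submersion $F\to S^{N-1}$ and an embedding $F\times\mathbb R^{k-1}\subset\mathbb R^{n-1}$. Take its product with $\mathbb R$ and apply Proposition 4.1. We obtain a Lagrangian embedding of $\mathbb R^n$, standard outside a compact set, with image $L$ and generating function $f$.

Because $\mathcal H$ is an infinite loop space and $\alpha$ is divisible by two,
$$\alpha\circ\theta_F=\alpha(\pm\theta+\tau)=\pm\alpha\theta .$$
This class has order $p$ in $\pi_n\mathcal P$. By Lemma 2.2, its image $\phi\in\pi_n\mathcal T$, which is the asymptote of $f$, also has order $p$. By (B),
$$\phi\notin\operatorname{im}(\pi_n\mathcal Q\to\pi_n\mathcal T).\tag{5}$$

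**Part 2.** Place $f$ over a chart of $M_0$, extend it by $Q_0$, and pull it back to $M=M_0\times X$. It generates a closed exact embedded Lagrangian diffeomorphic to $M$. Its asymptote is $\phi\circ c$, where $c:M\to M_0\to S^n$ is the projection followed by the collapse map.

If this Lagrangian were Hamiltonian isotopic to the zero section, Proposition 3.1 would lift $\phi\circ c$ to $\mathcal Q$. Since $M_0$ is stably parallelizable, the Pontryagin–Thom construction gives a stable map $S^n\to\Sigma^\infty M_+$ whose composite with $c$ has degree one. Since $\mathcal Q\to\mathcal T$ is an infinite loop map, we can pull the lift back along this stable map. That lifts $\phi$ to $\pi_n\mathcal Q$, contradicting (5).

**Part 1.** A compactly supported Hamiltonian isotopy unknotting $L$ would extend to $T^*S^n$. This contradicts Part 2 for $M=S^n$.

**Part 3.** By Remark 4.2, the slices $z_k=s$ give a loop of embedded Lagrangian planes in $T^*\mathbb R^{n-1}$, standard outside a fixed compact set. Place them over a chart of $M'$, to get a loop $L_s$ based at the zero section.

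Any smooth loop of closed exact Lagrangians in $T^*M'$ has a suspension. Choose primitives $h$ of the Liouville form $\lambda_{\rm can}$, depending smoothly on $s$. On the total space of the loop, $dh-\lambda_{\rm can}=\sigma\,ds$ for some function $\sigma$. Adding the coordinates $(s,\sigma)$ embeds the total space as an exact Lagrangian in $T^*(M'\times S^1)$.

The choices of $h$ form a convex set. So a nullhomotopy of the loop, which we may take to be smooth, gives an exact Lagrangian isotopy from its suspension to the zero section. Such an isotopy extends to a Hamiltonian one. But the suspension of our loop, with $h=f$, is the Lagrangian of Part 2 for $M=M_0=M'\times S^1$. Hence the loop is not contractible. ∎
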